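# Explicit formulas without analytic continuation: the converse of the LSD method and the Bateman–Diamond conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an explicit formula for the prime sums of a divisor-bounded multiplicative function, assuming only that its partial sums are known up to a power of the logarithm. For functions with small partial sums, the formula involves boundedly many zeros of a Dirichlet polynomial, is uniform in the conductor, and has the optimal exponent. The method gives a converse to the Landau–Selberg–Delange theorem. It also proves the 1969 conjecture of Bateman and Diamond on the remainder in Beurling's prime number theorem. Finally, we determine the optimal exponent in the Granville–Koukoulopoulos theorem for all values of the parameters.

## 1. Introduction

For a multiplicative function $f$, define $\Lambda_f$ by $f\log=f*\Lambda_f$, and put $\psi_f(x)=\sum_{n\le x}\Lambda_f(n)$. For real $k>0$, let $\mathcal F(k)$ be the class of $f$ with $|\Lambda_f|\le k\Lambda$. The Landau–Selberg–Delange (LSD) method passes from $\psi_f(x)\approx\alpha x$ to
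$$\sum_{n\le x}f(n)\approx xM(\log x),\qquad M(u)=\sum_{j=0}^J a_j\frac{u^{\alpha-j-1}}{\Gamma(\alpha-j)}.\tag{1}$$
Granville and Koukoulopoulos [GK] asked what survives when the error term is too weak to continue the Dirichlet series past $\Re s=1$. We treat this question in both directions. Zeros are always counted with multiplicity.

### 1.1. From integers to primes

Suppose that $f\in\mathcal F(k)$, $A>k+1$, $Q\ge3$, and
$$\Big|\sum_{n\le x}f(n)\Big|\le\frac{x(\log Q)^{A-k-1}}{(\log x)^A}\qquad(x\ge Q).\tag{2}$$
The following results are known.

- For $k=1$, Koukoulopoulos [K1] proved uniform estimates for $\psi_f$. For large $A$, the exponent in his general estimate is about $2A/3$.
- For integer $k$ and $A>k+2$, Koukoulopoulos and Soundararajan [KS] proved that $\sum_{p\le x}(f(p)+p^{i\gamma_1}+\dots+p^{i\gamma_m})\log p=o(x)$ for some real $\gamma_j$, with $m\le k$. Sachpazis [Sa] extended this to $A>k+1$. These results are not uniform in $f$.
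- Koukoulopoulos [K2] recently evaluated $\sum_p\Re f(p)/p$ over intervals, uniformly and up to $O(1)$. He is guided by a heuristic explicit formula, notes that (2) provides no zeros to the left of $\Re s=1$, and leaves open a uniform estimate for $\psi_f$ when $k>1$.

We prove such an explicit formula, using the zeros of a truncation of the Dirichlet series.

**Theorem 1.** *Let $k>0$ and $\delta=A-k-1>0$.*

*(a) There are $c,C,w_0>0$, depending only on $k$ and $A$, with the following property. Let $f\in\mathcal F(k)$ satisfy (2), let $X=Q^w$ with $w\ge w_0$, and put $y=X^{1/(C\log w)}$ and $T=w^\delta(C\log w)^{-A}$. Then $\sum_{n\le y}f(n)n^{-s}$ has at most $k$ zeros $\rho$ in the region $\Re s\ge1-c/\log y$, $|\Im s|\le T$. They satisfy $\Re\rho<1+1/\log X$, and*
$$\psi_f(x)=-\sum_\rho\frac{x^\rho}{\rho}+O_{k,A}\Big(\frac{x(\log w)^A}{w^{\delta}}\Big)\qquad(\sqrt X\le x\le X).$$

*(b) For integer $k$, the exponent $\delta$ is optimal. This remains so if the zeros may be replaced by any $k$ or fewer nonzero numbers with real part at most $1+1/\log X$.*

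The method also allows a main term. I know of no earlier converse to (1) for general $\alpha$.

**Theorem 2.** *Let $f\in\mathcal F(k)$ and $\delta=A-k-1>0$. Suppose that $\sum_{n\le x}f(n)=xM(\log x)+O(x(\log x)^{-A})$, with $M$ as in (1), $\Re\alpha>0$ and $a_0\ne0$. There are constants $d_{m,j}$ such that, for large $X$ and $\sqrt X\le x\le X$,*
$$\psi_f(x)=\alpha x+x\sum_{\substack{m\ge1,\ j\ge0\\ m\Re\alpha+j<\delta}}\frac{d_{m,j}(\log x)^{-m\alpha-j}}{\Gamma(1-m\alpha-j)}-\sum_\rho\frac{x^\rho}\rho+O\Big(\frac{x(\log\log x)^A}{(\log x)^\delta}\Big).$$
*Here $\rho$ runs over at most $k+\Re\alpha$ numbers depending on $X$, with $\Re\rho<1+1/\log X$ and $|\Im\rho|\gg1$. Moreover, there are nonzero real numbers $\gamma_1,\dots,\gamma_r$, with $r\le k+\Re\alpha$, such that*
$$\sum_{p\le x}\big(f(p)-\alpha+p^{i\gamma_1}+\dots+p^{i\gamma_r}\big)\log p=o(x).$$

### 1.2. The Bateman–Diamond conjecture

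Let $1<p_1\le p_2\le\cdots\to\infty$ be a system of Beurling primes. Let $\mathcal N(x)$ count their products up to $x$, with multiplicity, and define $\pi$ and $\psi$ as usual. Malliavin's problem asks for the best exponent $\beta'$ such that
$$\mathcal N(x)=ax+O\big(xe^{-c_1(\log x)^\beta}\big)\qquad(a,c_1>0)\tag{3}$$
implies $\pi(x)=\operatorname{Li}(x)+O(xe^{-c_2(\log x)^{\beta'}})$ for some $c_2>0$.

For $\beta=1$ the answer is $1/2$, by Landau's method and the example of [DMV]. For $0<\beta<1$, Malliavin [Ma] obtained $\beta/10$. Hall [H] obtained $\beta/7.91$, and his argument can be refined to give $\beta/(\beta+6.91)$; see [DZ, Br]. Bateman and Diamond [BD] conjectured that the answer is $\beta/(\beta+1)$, and Broucke [Br] proved that no larger exponent is possible. Part (a) below proves the conjecture.

**Theorem 3.** *(a) If (3) holds with $0<\beta<1$, then for some $c_2>0$,*
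$$\pi(x)=\operatorname{Li}(x)+O\big(x\exp(-c_2(\log x)^{\beta/(\beta+1)})\big).$$

*(b) If $\mathcal N(x)=ax+O(x(\log x)^{-A})$ with $a>0$ and $A>2$, then*
$$\psi(x)=x+O\big(x(\log\log x)^A(\log x)^{2-A}\big).$$

In (b), the earlier exponent known to me [We] grows like $A/3$. I do not claim that the exponents in Theorems 2 and 3(b) are optimal.

### 1.3. From primes to integers

Suppose that $f\in\mathcal F(k)$, $A>0$, and
$$|\psi_f(x)-\alpha x|\le K_0\,x(\log x)^{-A}\qquad(x\ge2).\tag{4}$$
Let $J$ be the largest integer below $A$, and let $a_j$ be the Taylor coefficients of $s^{-1}(s-1)^\alpha\sum f(n)n^{-s}$ at $s=1$. Granville and Koukoulopoulos proved (1) with error $O(x(\log x)^{k-1-A})$, with an extra factor $\log\log x$ for integer $A$. De la Bretèche and Tenenbaum [BT] studied the problem under other hypotheses.

Write $h_j$ for the Fourier coefficients of a function $h$ on $\mathbb R/2\pi\mathbb Z$. For $|\alpha|\le k$, put
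$$\mu=\max\{|h_1|:\ \|h\|_\infty\le k,\ h_0=\alpha\},\qquad\Theta=\max(\Re\alpha,\mu).$$

**Theorem 4.** *Under (4), for every $\varepsilon>0$,*
$$\sum_{n\le x}f(n)=xM(\log x)+O_{k,\alpha,A,K_0,\varepsilon}\big(x(\log x)^{\Theta-1-A+\varepsilon}\big).$$
*For all $k,\alpha,A$ and all sufficiently large $K_0$, the number $\Theta$ cannot be decreased.*

By Bessel's inequality, $\mu^2\le k^2-|\alpha|^2$. Hence $\Theta<k$ unless $\alpha\in\{0,k\}$.

### 1.4. Method

We truncate the remainder in the hypothesis, which produces a function $G$ that does continue analytically. The discarded tail enters the logarithm of the Dirichlet series through a linear term, estimated as a convolution, and a quadratic term, estimated by Plancherel's theorem. Landau's local method then applies to $G$.

Our zero count is a uniform variant of the positivity argument of [KS]. Uniformity in $Q$ comes from removing small primes, as in [K1]. We do this with truncated exponentials, as in [FH, RS]. The proof of Theorem 4 also uses ideas from Halász's method [GHS] and from [HT].

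We use the following standard facts.

**Landau's lemma** [Ti, §3.9]. If $g$ is analytic and $|g(z)/g(z_0)|\le e^B$ on $|z-z_0|\le r$, where $B\ge1$, then
$$\frac{g'}g(z)=\sum_{g(\rho)=0,\ |\rho-z_0|\le r/2}\frac1{z-\rho}+O(B/r)\qquad(|z-z_0|\le r/4).$$

**Classical estimates** [MV, Ch. 6]. In the classical zero-free region, $\zeta'/\zeta(s)=-1/(s-1)+O(\log(|t|+3))$, and $|\log\zeta(s)|\le\log\log(|t|+3)+O(1)$ when $|t|\ge1$. We also use the prime number theorem with its classical remainder.

## 2. Set-up

We prove Theorems 1(a), 2 and 3 together, as Cases I, II and III. In Case I, put $\alpha=0$ and $M=0$. In Case III, $n$ runs over the generalized integers, $f=1$, $k=\alpha=1$ and $M=a$. In Case I, implied constants depend only on $k$ and $A$. Otherwise they may depend on $f$ or on the prime system.

We use the variable $z=s-1=\sigma+it$, and write
$$F(z)=\sum f(n)n^{-1-z},\qquad\hat g(z)=\int_0^\infty g(u)e^{-zu}\,du.$$
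In each case the integers have a positive finite density. Thus $\sum n^{-1-\sigma}\asymp1/\sigma$ and $\sum n^{-1-\sigma}\log n\ll\sigma^{-2}$ for $0<\sigma\le1$. If $f^{-1}$ is the Dirichlet inverse of $f$, the Euler product gives
$$\sum\frac{|f(n)|+|f^{-1}(n)|}{n^{1+\sigma}}\ll\sigma^{-k},\qquad\sum\frac{\Lambda(n)}{n^{1+\sigma}}\ll\frac1\sigma.\tag{5}$$
Define $R$ by
$$e^{-u}\sum_{n\le e^u}f(n)=M(u)1_{u\ge1}+R(u).$$
Let $\hat M$ denote the transform of $M(u)1_{u\ge1}$. Then $F=(1+z)(\hat M+\hat R)$.

### Parameters

Put $U=\log X$, $V=U/L$ and $y=e^V$. Except in Theorem 3(a), take
$$L=C\log w,\qquad T=w^\delta L^{-A},$$
where $w=U$ in Cases II and III. In Theorem 3(a), take
$$L=U^{\beta/(\beta+1)}=V^\beta,\qquad T=e^{L/C}.$$
The large constant $C$ is chosen in Section 6. Until then implied constants do not depend on it. We always assume that $w$, or $U$ in Theorem 3(a), is large in terms of all constants chosen. Thus $L,V,T\to\infty$, while $\log T\ll L$ and $\log T=o(V)$. In Case I we have $V\ge\log Q$.

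### Truncation

Put
$$E(u)=\big(R(u)-R(V)e^{V-u}\big)1_{u>V},\qquad G=F-(1+z)\hat E.\tag{6}$$
The hypotheses and the choice of parameters give
$$\|E\|_\infty\ll\frac1{TU^{k+1}},\qquad\|E\|_1\ll\frac1{LTU^k}.\tag{7}$$
Also,
$$G(z)=(1+z)\Big(\hat M(z)+\int_0^VR(u)e^{-zu}du\Big)+R(V)e^{-Vz}.\tag{8}$$
In Case I this equals $\sum_{n\le y}f(n)n^{-1-z}$.

In Cases II and III, the series for the incomplete gamma function gives $\hat M=z^{-\alpha}a(z)+b_0(z)$, where $a(z)=\sum a_jz^j$ and $b_0$ is entire. This continues $G$ to the plane cut along $(-\infty,0]$. In Case III there is just a simple pole at $0$. Rotating the ray of integration shows that $\hat M$ is bounded when $|\sigma|\le1$ and $|t|\gg1$. Near $0$, write
$$G=(1+z)z^{-\alpha}\big(a(z)+z^\alpha b_V(z)\big),\qquad b_V=b_0+\int_0^VR(u)e^{-zu}du+\frac{R(V)e^{-Vz}}{1+z}.\tag{9}$$
Since $R$ is integrable, we have $b_V\ll1$ and $b_V'\ll V$ for $|z|\le1/2$, $\sigma\ge-1/V$. As $a_0\ne0$ and $\Re\alpha>0$, there is a constant $t_0>0$ such that
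$$G(z)\ne0,\qquad\frac{G'}G(z)=-\frac\alpha z+O\big(V+|z|^{\Re\alpha-1}\big)\qquad(|\sigma|\le1/V,\ |t|<2t_0).\tag{10}$$
In Case I, put $t_0=0$.

### Smoothing

Call a smooth function $\chi$ *admissible* if it is supported in $[-1,1]$ and $\chi,\chi',\chi'',\chi'''\ll1$. Fix an admissible $\chi_0$ equal to $1$ on $[-1/2,1/2]$. For $U/4\le u\le2U$, put
$$I_\sigma(H)=\frac1{2\pi}\int\frac{H(z)e^{zu}}{1+z}\,\chi(t/T)\,dt,\qquad I=I_{1/U}.$$
We take $\chi=\chi_0$ unless stated otherwise.

If $H=\sum b_nn^{-1-z}$ converges absolutely for $\sigma>0$, then
$$e^{-u}\sum_{n\le e^u}b_n-I(H)\ll\sum\frac{|b_n|}{n^{1+1/U}}\Big(\frac1{(1+T|u-\log n|)^2}+\frac{e^{-|u-\log n|/2}}T\Big).\tag{11}$$
To see this, let $\sigma=1/U$ and $K(v)=e^{-(1+\sigma)v}1_{v\ge0}$. Let $\phi$ be the inverse Fourier transform of $\chi_0$, and put $\phi_T(v)=T\phi(Tv)$. The left side of (11) equals
$$e^{\sigma u}\sum b_nn^{-1-\sigma}(K-K*\phi_T)(u-\log n).$$
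The function $\phi$ is rapidly decreasing and has integral $1$. Splitting $\int(K(v)-K(v-h))\phi_T(h)\,dh$ at $|h|=|v|/2$ gives (11).

To move the line of integration, put $\Psi=He^{zu}/(1+z)$. Suppose that $\Psi$ has only simple poles $\rho$ in the rectangle $\sigma_1\le\sigma\le1/U$, $|t|\le T$, with none on the vertical sides. Green's theorem applied to $\chi(t/T)\Psi(z)\,dz$ gives
$$I(H)=I_{\sigma_1}(H)+\sum_\rho\chi\Big(\frac{\Im\rho}T\Big)\operatorname{Res}_\rho\Psi+O\Big(\frac1T\iint|\chi'(t/T)\Psi|\,d\sigma\,dt\Big).\tag{12}$$
If $H$ also has a cut along the negative axis and $\chi=\chi_0$, one adds $\frac1{2\pi i}\int_{\mathcal H}\Psi\,dz$. Here $\mathcal H$ runs from $\sigma_1$ below the cut, around $|z|=1/(2U)$, and back above the cut. For fixed $\nu$ and $\sigma_1\le-1/U$, Hankel's formula gives
$$\frac1{2\pi i}\int_{\mathcal H}z^{-\nu}e^{zu}dz=\frac{u^{\nu-1}}{\Gamma(\nu)}+O\big(U^{\Re\nu-1}e^{\sigma_1u/2}\big),\qquad\int_{\mathcal H}|z^{-\nu}e^{zu}\,dz|\ll U^{\Re\nu-1}.\tag{13}$$

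Finally, if $g(t)$ is the Fourier transform of a finite measure, let $\|g\|_{\mathcal A}$ be the total variation of that measure. This norm is submultiplicative and invariant under dilation. For compactly supported $g$ and $\sigma\ge0$, writing the integral as a convolution gives
$$\Big|\frac1{2\pi}\int\hat E(\sigma+it)g(t)e^{itu}dt\Big|\le\|E\|_\infty\|g\|_{\mathcal A}.\tag{14}$$

## 3. Removing the tail

**Lemma 5.** *Put $Y=1-G/F$.*

*(a) For $N\ge1$, $\sigma\ge1/U$ and $|t|\le NT$, we have $Y\ll N/L$.*

*(b) For every admissible $\chi$, we have $I(F'/F)=I(G'/G)+O(1/T)$.*

*Proof.* We have $Y=(1+z)\hat E/F$. Here $|\hat E|\le e^{-\sigma V}\|E\|_1$, and $1/F\ll U^k$ by (5). So (a) follows from (7).

Next, $G'/G-F'/F=(\log(1-Y))'$. Integrating by parts on $\sigma=1/U$ gives
$$I(G'/G)-I(F'/F)=\frac1{2\pi}\int\big(Y+O(|Y|^2)\big)\frac{e^{zu}\omega(t)}{1+z}\,dt,$$
where
$$\omega(t)=\Big(u-\frac1{1+z}\Big)\chi(t/T)-\frac iT\chi'(t/T).$$
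We have $\|\omega\|_{\mathcal A}\ll U$, and $\|1/F\|_{\mathcal A}\ll U^k$ by (5). By (14) and (7), the linear term is $\ll U^{k+1}\|E\|_\infty\ll1/T$. By Plancherel's theorem, the quadratic term is
$$\ll TU^{2k+1}\|E\|_2^2\le TU^{2k+1}\|E\|_1\|E\|_\infty\ll1/T.\qquad\square$$

## 4. The zeros of $G$

Put $\kappa=k$ in Cases I and II, and $\kappa=0$ in Case III. In every case $\kappa\Lambda+\Re\Lambda_f\ge0$.

**Lemma 6.** *There is a constant $c\in(0,1/2]$, independent of $C$, such that the multiset $\mathcal Z$ of zeros of $G$ in $\sigma\ge-c/V$, $|t|\le2T$ has at most $\kappa+\Re\alpha$ elements. In Case III it is empty. Moreover,*
$$\frac{G'}G(z)=\sum_{\rho\in\mathcal Z}\frac1{z-\rho}+O(V)\qquad\Big(-\frac c{2V}\le\sigma\le\frac1V,\quad t_0\le|t|\le T\Big).\tag{15}$$

*Proof.* We shall choose a large constant $N$ and a small constant $\eta$. While counting zeros, implied constants are independent of both.

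**A local formula.** Let $t_0\le|t|\le NT$, $z_0=1/V+it$ and $r=\log(TV)/V=o(1)$. By (8) and (5), we have $G\ll NTV^ke^{rV}$ on $|z-z_0|\le r$. By Lemma 5(a) and (5), $|G(z_0)|\gg V^{-k}$. Landau's lemma therefore applies with $B\ll\log(TV)$, and gives
$$\frac{G'}G(\sigma+it)=\sum_{|\rho-z_0|\le r/2}\frac1{\sigma+it-\rho}+O(V)\qquad(|\sigma|\le1/V).\tag{16}$$
All these zeros satisfy $\Re\rho<1/U$, by Lemma 5(a).

**Counting zeros.** Let $m=\lfloor\kappa+\Re\alpha\rfloor+1$. Suppose that $G$ has zeros $\rho_1,\dots,\rho_m$ with $\Re\rho_j\ge-\eta^2/V$ and ordinates $|\gamma_j|\le2T$. Take
$$\sigma=\eta/V,\qquad h(t)=\frac{\sigma}{\sigma^2+t^2}.$$
Since $L\ge\eta^{-2}$, we have $|\Re\rho_j|\le\eta\sigma$. Hence
$$\Re\frac1{\sigma+it-\rho_j}\ge(1-3\eta)h(t-\gamma_j).$$
Every term in (16) has positive real part. If $\rho_j$ lies outside the disc in (16), then $h(t-\gamma_j)\ll V$. Also, Lemma 5(a) and Cauchy's estimate give $F'/F-G'/G\ll N/(L\sigma)\le V$. Therefore
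$$\Re\frac{F'}F(\sigma+it)\ge(1-3\eta)\sum_jh(t-\gamma_j)-\Re\frac\alpha{\sigma+it}-O(V)\qquad(|t|\le NT).$$
For $|t|<t_0$ this follows instead from (10), which also shows that $|\gamma_j|\ge2t_0$.

Put $\Phi(t)=\sum(\kappa\Lambda(n)+\Lambda_f(n))n^{-1-\sigma-it}$. Using the classical estimate for $\zeta'/\zeta$ when $\kappa\ne0$, we get
$$\Re\Phi(t)\le\kappa h(t)+\Re\frac\alpha{\sigma+it}-(1-3\eta)\sum_jh(t-\gamma_j)+O\Big(\frac{\eta+1_{|t|>NT}}\sigma\Big).\tag{17}$$
For $|t|>NT$ this is trivial by (5).

Fix $\vartheta\in(0,1)$ with $\vartheta m>\kappa+\Re\alpha$. For $\nu\in\mathbb Z^m$, put $|\nu|=\sum|\nu_j|$ and $t_\nu=\sum\nu_j\gamma_j$. The sum $\sum_\nu\vartheta^{|\nu|}n^{-it_\nu}$ is a product of Poisson kernels, so it is nonnegative. Consequently
$$\sum_\nu\vartheta^{|\nu|}\Re\Phi(t_\nu)\ge0.$$
Let $S=\sum_\nu\vartheta^{|\nu|}h(t_\nu)$, so that $S\ge h(0)=1/\sigma$. Shifting $\nu_j$ by $1$, and using the symmetry $\nu\mapsto-\nu$, we find
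$$\sum_\nu\vartheta^{|\nu|}h(t_\nu-\gamma_j)\ge\vartheta S,\qquad\sum_\nu\vartheta^{|\nu|}\Re\frac\alpha{\sigma+it_\nu}=S\,\Re\alpha.$$
Summing (17) and dividing by $S$ gives
$$(1-3\eta)\vartheta m\le\kappa+\Re\alpha+O\Big(\eta\sum_\nu\vartheta^{|\nu|}+\sum_{|\nu|>N/2}\vartheta^{|\nu|}\Big).$$
This is false for large $N$ and small $\eta$. The count follows, with $c=\eta^2$.

In Case III there is thus at most one zero in $\mathcal Z$. The set is symmetric under conjugation and has no real element, by (10). So it is empty.

**Proof of (15).** Subtract (16) at $z_0$ from (16) at $z$. By (5) and Lemma 5(a), $G'/G(z_0)\ll V$. So the positive numbers $\Re\frac1{z_0-\rho}$ in (16) have sum $O(V)$.

A zero $\rho\notin\mathcal Z$ in the disc has $\Re\rho<-c/V$. Thus $|z-\rho|\asymp|z_0-\rho|$, and
$$\frac1{z-\rho}-\frac1{z_0-\rho}\ll\frac1{V|z_0-\rho|^2}\le\Re\frac1{z_0-\rho}.$$
For $\rho\in\mathcal Z$ we have $1/(z_0-\rho)\ll V$, and also $1/(z-\rho)\ll V$ if $\rho$ is outside the disc. This proves (15). $\square$

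Choose $\sigma_1\in[-c/(2V),-c/(4V)]$ at distance $\gg1/V$ from the real parts of all elements of $\mathcal Z$. Then $e^{\sigma_1u}\le e^{-cL/16}$. By (10) and (15),
$$I_{\sigma_1}(G'/G)\ll VTe^{-cL/16}.\tag{18}$$

## 5. Uniformity in the conductor

In Case I, $V$ may be arbitrarily large compared with $w$. We must therefore remove the factor $V$ from (18).

**Lemma 7.** *In Case I, $I_{\sigma_1}(G'/G)\ll Te^{-cL/16}$.*

*Proof.* Write $\|g\|_\sigma^2=\int|g(z)|^2|1+z|^{-2}dt$. For $g=\sum g_nn^{-1-z}$, Plancherel's theorem gives
$$\|g\|_\sigma^2=2\pi\int_0^\infty\Big|\sum_{n\le e^v}g_n\Big|^2e^{-2(1+\sigma)v}dv.\tag{19}$$
In particular, for Dirichlet polynomials of length $y^{O(1)}$, the norms with $|\sigma|\le1/V$ are all comparable.

For $j\ge0$, let $D_j$ be the part of the series for $\log F$ with $2^{-j-1}V<\log n\le2^{-j}V$. Put $D=\sum_jD_j$ and $D_*=\log F-D$. The estimates of Mertens and Chebyshev, with (19), give
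$$D_j\ll1,\quad\|D_j\|_\sigma^2\ll2^j/V\qquad(|\sigma|\le1/V).$$
On $\sigma=1/V$ they also give $D_*\ll1$ and $\|D_*\|_\sigma^2\ll1/V$.

Let $e_m(v)=\sum_{i\le m}v^i/i!$. Since the $D_j$ are bounded, we can fix $m=m(k)$ so that
$$|e^{D_j}e_{m+j}(-D_j)-1|\le4^{-j-1}\min(1,|D_j|^2)\qquad(j\ge0,\ |\sigma|\le1/V).$$
The product $W=\prod_je_{m+j}(-D_j)$ is a Dirichlet polynomial of length at most $y^{2m+2}$. In the strip $|\sigma|\le1/V$ it equals $e^{-D+\Delta}$, where $\Delta$ is analytic and
$$\Delta\ll1,\qquad\int\frac{|\Delta|}{|1+z|^2}\,dt\ll\sum_j4^{-j}\|D_j\|_\sigma^2\ll\frac1V.$$

Put $B=GW$, a Dirichlet polynomial of length at most $y^{2m+3}$. On $\sigma=1/V$ we have
$$B=e^{D_*+\Delta}-(1+z)\hat EW,\qquad W\ll V^k.$$
Hence $\|B-1\|_{1/V}^2\ll1/V+V^{2k}\|E\|_2^2\ll1/V$. By comparability of the norms, the same bound holds throughout the strip. Cauchy's formula on circles of radius $1/(4V)$ now gives, on $\sigma=\sigma_1$,
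$$\|B-1\|_\sigma^2\ll\frac1V,\qquad\|B'\|_\sigma^2\ll V,\qquad\int\frac{|\Delta'|}{|1+z|^2}\,dt\ll1.\tag{20}$$

For $|t|\le T$ and $\sigma=1/V$, we have $|B|=|e^{D_*+\Delta}(1-Y)|\asymp1$. On passing to $\sigma=\sigma_1$, the modulus $|G|$ changes by a factor $\asymp1$, by (15) and the choice of $\sigma_1$. So does $|W|$, since $D'\ll V$. Thus $|B(\sigma_1+it)|\asymp1$.

Now write
$$\frac{G'}G=(B'+D')+\frac{B'(1-B)}B-\Delta'.$$
By (20) and Cauchy–Schwarz, the last two terms contribute $O(Te^{\sigma_1u})$ to $I_{\sigma_1}$.

The first term is a Dirichlet polynomial $\sum d_nn^{-1-z}$ with $\sum|d_n|n^{-1-\sigma_1}\ll V^{2k+1}$. On its support, $u-\log n\ge V$. Repeated integration by parts gives
$$\int e^{it(u-\log n)}\frac{\chi_0(t/T)}{1+z}\,dt\ll V^{-2k-1}.$$
So this term contributes $O(e^{\sigma_1u})$. $\square$

## 6. Proofs of Theorems 1–3

Fix $C$ large. Then $e^{-cL/32}\ll1/T$ and $I_{\sigma_1}(G'/G)\ll1/T$. The second bound follows from Lemma 7 in Case I and from (18) otherwise.

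Apply (12) to $H=-G'/G$. By (10) and (15), we have $H\ll V+\sum_{\rho\in\mathcal Z\cup\{0\}}|z-\rho|^{-1}$ in the rectangle. The error in (12) is therefore
$$\ll\frac1T\Big(\frac{V\log T}U+\frac1V\Big)\ll\frac1T.$$
If $\rho\in\mathcal Z$ has $\Re\rho<\sigma_1$ or $|\Im\rho|>T/2$, then $e^{\rho u}/(1+\rho)\ll1/T$. Such zeros may be included or omitted freely. With Lemma 5(b), we obtain
$$I(-F'/F)=\mathcal M(u)-\sum_{\rho\in\mathcal Z}\frac{e^{\rho u}}{1+\rho}+O(1/T).$$
Here $\mathcal M=0$ in Case I and $\mathcal M=1$ in Case III. In Case II,
$$\mathcal M(u)=-\frac1{2\pi i}\int_{\mathcal H}\frac{G'}G(z)\frac{e^{zu}}{1+z}\,dz.$$

To remove the smoothing, we need
$$\sum_{|\log n-u|\le1/T}\frac{\Lambda(n)}n\ll\frac1T\qquad(U/4\le u\le2U).\tag{21}$$
In Cases I and II this follows from the Brun–Titchmarsh inequality.

In Case III, the argument above gives $I(-F'/F)=\chi(0)+O(1/T)$ for every admissible $\chi$. Choose an admissible $\chi_+$ whose inverse Fourier transform $\phi_+$ is nonnegative, and positive on $[-1,1]$. The convolution square of a suitable even bump function will do. Take
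$$\chi(\tau)=\chi_+(\tau)\Big(\frac{1+1/U}T+i\tau\Big).$$
Then $\chi(t/T)/(1+z)=\chi_+(t/T)/T$ on $\sigma=1/U$, and $\chi(0)\ll1/T$. Hence
$$\sum\Lambda(n)n^{-1-1/U}\phi_+(T(u-\log n))\ll1/T,$$
which implies (21).

Now let $U/2\le u\le U$. In (11), use (21) for $|u-\log n|\le U/4$ and (5) for the other $n$. This yields
$$e^{-u}\psi_f(e^u)=\mathcal M(u)-\sum_{\rho\in\mathcal Z}\frac{e^{\rho u}}{1+\rho}+O(1/T).\tag{22}$$

**Theorem 1(a)** follows from (22) and Lemma 6 on returning to $s=1+z$.

**Theorem 3** follows with $u=U$, since $\mathcal Z$ is empty. In part (a) we pass from $\psi$ to $\pi$ by partial summation. Higher prime powers are negligible because $\pi(x)\le\mathcal N(x)\ll x$.

### Proof of Theorem 2

We have $\int|R(v)|v^\delta dv<\infty$. Taylor's formula therefore gives $b_V(z)=b(z)+O(V^{-\delta})$ for $|z|\le1/V$, where
$$b(z)=b_0(z)+\sum_{0\le j<\delta}\frac{(-z)^j}{j!}\int_0^\infty R(v)v^j\,dv.$$
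Let $G_0$ be given by (9) with $b$ in place of $b_V$. Cauchy's estimate gives $G'/G-G_0'/G_0\ll UV^{-\delta}$ on $\mathcal H$. So replacing $G$ by $G_0$ changes $\mathcal M$ by $O(V^{-\delta})=O(1/T)$.

Near $0$ there is a convergent power series in $z$ and $z^\alpha$, independent of $X$:
$$-\frac{zG_0'(z)}{(1+z)G_0(z)}=\sum_{m,j\ge0}d_{m,j}z^{m\alpha+j},\qquad d_{0,0}=\alpha.$$
Keep the terms with $m\Re\alpha+j<\delta$, with remainder $O(|z|^\delta)$, and apply (13). The main terms with $m=0$ and $j\ge1$ vanish. With (22), this proves the first assertion.

For the second, fix $\theta$ with $k<\theta<\min(\lfloor k\rfloor+1,A-1)$, and let $\gamma\ne0$ be real. Since $\int|R(v)|v^\theta dv<\infty$, Taylor's formula in (8) gives a polynomial $P_\gamma$ of degree at most $k$, independent of $V$, such that
$$G(z)=P_\gamma(z-i\gamma)+O_\gamma\big(|z-i\gamma|^\theta+V^{-\theta}\big)$$
for $z$ near $i\gamma$ with $\sigma\ge-1/V$. Let $V\to\infty$ and use $|F(\sigma+i\gamma)|\gg\sigma^k$. This shows that $P_\gamma$ is not identically zero. Let $m(\gamma)\le k$ be its order of vanishing at $0$.

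Fix $\lambda$ with $1<\lambda<\theta/k$. For a small constant $\varepsilon_\gamma>0$, the lowest term of $P_\gamma$ dominates when $V^{-\lambda}\le|z-i\gamma|\le\varepsilon_\gamma$. By Rouché's theorem, $G$ has exactly $m(\gamma)$ zeros with $|z-i\gamma|\le\varepsilon_\gamma$ and $\sigma\ge-1/V$. They all lie within $V^{-\lambda}=o(1/U)$ of $i\gamma$. Lemma 6 now gives $\sum_\gamma m(\gamma)\le k+\Re\alpha$.

For fixed $T_0$ and large $X$, compactness and (10) show that these zeros account for all elements of $\mathcal Z$ of height at most $T_0$. The others contribute $O(1/T_0)$ to (22). Hence
$$\psi_f(x)=\alpha x-\sum_\gamma m(\gamma)\frac{x^{1+i\gamma}}{1+i\gamma}+o(x).$$
The prime number theorem completes the proof. $\square$

### Proof of Theorem 1(b)

Let $U=\log X$ be large and $\eta=U^{-\delta}$. Define $f\in\mathcal F(k)$ by the Dirichlet series
$$\zeta(s)^{-k}\prod_{j=1}^{k+1}\zeta(s+j/U)^\eta.$$
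Since $k$ is an integer, this function is analytic in the classical zero-free region, apart from a cut ending at $s=1-1/U$. Its jump across the cut at $s=1-r$ is $\ll\eta r^k\prod_j|r-j/U|^{-\eta}$. The product has mean $O(1)$ on every interval of length $1/U$, because $U^\eta\ll1$. Perron's formula and the usual contour shift give, uniformly for $u\ge1$,
$$e^{-u}\sum_{n\le e^u}f(n)\ll\eta u^{-k-1}e^{-u/(2U)}+e^{-c_3\sqrt u}\ll u^{-A}.$$
So (2) holds with $Q$ depending only on $k$ and $A$. By the prime number theorem,
$$e^{-u}\psi_f(e^u)=-k+\eta\sum_{j=1}^{k+1}\frac{e^{-ju/U}}{1-j/U}+o(\eta)\qquad(U/2\le u\le U).$$

Take any $k$ or fewer nonzero numbers $\rho$ with $\Re\rho\le1+1/U$, and put $d=U/(4k+4)$. The numbers $\lambda_j=e^{-jd/U}$, $0\le j\le k+1$, are separated by $\gg1$. So some $\lambda_{j_0}$ with $j_0\ge1$ is at distance $\gg1$ from every $e^{(\rho-1)d}$.

Let $\mathsf S$ be translation by $d$ in the variable $u$. The operator
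$$\prod_{j\ne j_0}(\mathsf S-\lambda_j)\prod_\rho\big(\mathsf S-e^{(\rho-1)d}\big)$$
has bounded coefficients and degree at most $2k+1$. Apply it at $u=U/2$ to the function $e^{-u}(\psi_f(e^u)+\sum_\rho e^{\rho u}/\rho)$. Up to $o(\eta)$, only the term $j_0$ survives, and it has size $\gg\eta$. Hence this function is $\gg\eta\asymp w^{-\delta}$ in modulus somewhere in $[U/2,U]$. $\square$

## 7. Proof of Theorem 4

### The upper bound

Let $\varepsilon$ be small. Now put $u=U=\log x$, $V=U^{1-\varepsilon}$, $y=e^V$ and $T=U^C$, with $C$ large. Redefine
$$R(v)=e^{-v}\sum_{2\le n\le e^v}\frac{\Lambda_f(n)-\alpha\Lambda(n)}{\log n}.$$
By (4), $R(v)\ll(1+v)^{-A-1}$. Also $\log F=\alpha\log\zeta(1+z)+(1+z)\hat R$.

Define $E$ from $R$ as in (6), so that $\|E\|_\infty\ll V^{-A-1}$ and $\|E\|_1\ll V^{-A}$. This time put
$$Y=(1+z)\hat E=\sum_{n>y}\frac{\Lambda_f(n)-\alpha\Lambda(n)}{n^{1+z}\log n},\qquad G=Fe^{-Y}.$$
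Thus $G$ is the Dirichlet series of another function in $\mathcal F(k)$. We use the following mean value estimate [GHS], a consequence of Brun–Titchmarsh:
$$\int_{-T}^T\Big|\sum_{n\ge T^2}b_n\Lambda(n)n^{-it}\Big|^2dt\ll\sum_{n\ge T^2}n|b_n|^2\Lambda(n).\tag{23}$$

**Step 1: $F,G\ll U^{\Theta+\varepsilon}$ for $1/U\le\sigma\le1$ and $|t|\le T$.**

For $|t|\le1$, both logarithms equal $-\alpha\log z+O(1)$, which suffices.

For $\xi\in\mathbb C$, let $m(\xi)$ be the mean of $|e^{i\vartheta}+\xi|$ over $\vartheta$. The set $\{(h_0,\Re h_1):\|h\|_\infty\le k\}$ is compact and convex. The maximum of $\Re h_1+\Re(h_0\bar\xi)$ on it is $km(\xi)$. The set contains $(\alpha,\mu)$ but not $(\alpha,\mu+\varepsilon/4)$. A separating hyperplane therefore gives a $\xi$ with
$$km(\xi)<\mu+\Re(\alpha\bar\xi)+\varepsilon/4.$$
Majorize $k|e^{i\vartheta}+\xi|$ by a trigonometric polynomial with constant term at most $km(\xi)+\varepsilon/4$. For $1\le|t|\le T$, the classical bound for $\log\zeta$ gives
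$$\log|F(z)|+\Re\big(\bar\xi\log F(\sigma)\big)\le k\sum\frac{\Lambda(n)|n^{it}+\xi|}{n^{1+\sigma}\log n}\le\Big(km(\xi)+\frac\varepsilon4\Big)\log\frac1\sigma+O(\log\log T).$$
Since $\log F(\sigma)=\alpha\log(1/\sigma)+O(1)$, the claim follows for $F$. The same proof applies to $G$.

**Step 2: $\|\chi_0(t/T)G(1/U+it)\|_{\mathcal A}\ll U^{\Theta+2\varepsilon}$.**

Write $G=G_1e^\ell$, where $\log G_1$ is the part of $\log G$ with $n\le T^2$. On each line $\sigma\ge0$ we have $\|G_1^{\pm1}\|_{\mathcal A}\ll(\log T)^k$. So in the range of Step 1, $e^\ell\ll P$, where $P=U^{\Theta+\varepsilon}(\log T)^k$.

We have $\ell'\ll1/\sigma$, and (23) gives $\int_{-T}^T|\ell'|^2dt\ll\sigma^{-1}$ and $\int_{-T}^T|\ell''|^2dt\ll\sigma^{-3}$. Thus $q(t)=\chi_0(t/T)(e^\ell)'(\sigma+it)$ satisfies
$$\|q\|_2\ll P\sigma^{-1/2},\qquad\|q'\|_2\ll P\sigma^{-3/2}.$$
The Carlson–Beurling inequality $\|q\|_{\mathcal A}^2\ll\|q\|_2\|q'\|_2$ gives $\|q\|_{\mathcal A}\ll P/\sigma$. Integrating over $1/U\le\sigma\le1$ and using $\|e^{\ell(1+it)}\|_{\mathcal A}\ll1$ proves the claim.

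**Step 3: removing the tail.**

Taylor's formula gives $F-G=GY+O((|F|+|G|)|Y|^2)$. By (14) and Step 2, $I(GY)\ll U^{\Theta+2\varepsilon}V^{-A-1}$. Use Plancherel's theorem for $|t|\le V^A$ and (23) for larger $|t|$. This gives
$$\int_{-T}^T\frac{|Y|^2}{|1+z|}\,dt\ll V^A\|E\|_2^2+V^{-A}\sum_{n>y}\frac{\Lambda(n)}{n\log^2n}\ll V^{-A-1}.$$
Hence $I(F)-I(G)\ll U^{\Theta+2\varepsilon}V^{-A-1}$.

Shiu's theorem [Sh] gives $\sum_{|\log n-v|\le1/T}\tau_k(n)/n\ll U^{k-1}/T$ for $v\asymp U$. Since $|f|\le\tau_k$, (11) yields
$$x^{-1}\sum_{n\le x}f(n)=I(F)+O(U^k/T).$$

**Step 4: the main term.**

We have $G=\zeta(1+z)^\alpha e^{D}$, where
$$D(z)=\sum_{2\le n\le y}\frac{\Lambda_f(n)-\alpha\Lambda(n)}{n^{1+z}\log n}=(1+z)\int_0^VR(v)e^{-zv}dv+R(V)e^{-Vz}.$$
Thus $G$ continues to the cut rectangle with $\sigma_1=-1/V$. It is $O(U^{3k})$ there when $|z|\ge1/(2U)$. By (12), $I(G)$ equals the integral over $\mathcal H$ up to $O(U^{3k}/T)$.

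For $|z|\le1/V$, Taylor's formula gives
$$D(z)=(1+z)\sum_{j\le J}\frac{(-z)^j}{j!}\int_0^\infty R(v)v^jdv+O(V^{-A}\log V).$$
The sum is the Taylor polynomial of $\hat R$ at $0$. Hence, on $\mathcal H$,
$$\frac{z^\alpha G(z)}{1+z}=\sum_{j\le J}a_jz^j+O(V^{-A}\log V).$$
By (13), $I(G)=M(U)+O(U^{\Re\alpha-1}V^{-A}\log V)$ when $C$ is large. Combining this with Step 3 and rescaling $\varepsilon$ proves the upper bound.

### Optimality

Suppose that the error term is $O(x(\log x)^{\theta-1-A})$ uniformly under (4). Note that (4) gives $a_j\ll1$. Taking Laplace transforms, we get, for a large fixed integer $N$,
$$\frac{d^N}{dz^N}\Big(\frac{F(z)}{1+z}-\sum_{j\le J}a_jz^{j-\alpha}\Big)\ll\sigma^{A-\theta-N}\qquad(0<\sigma\le1).\tag{24}$$
We test (24) on two families indexed by $U\to\infty$.

**If $\mu>0$, then $\theta\ge\mu$.** Translating an extremal function and taking Fejér means gives a trigonometric polynomial $h$ with $|h|\le k$, $h_0=\alpha$, and $h_1>0$ arbitrarily close to $\mu$. Put $\tau=U^A$ and $y_0=\exp((\log U)^3)$, and define
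$$\Lambda_f(n)=\Lambda(n)\big(\alpha+1_{n>y_0}\,n^{-1/U}(h(\tau\log n)-\alpha)\big).$$
By convexity, $f\in\mathcal F(k)$. For $x>y_0$ and $j\ne0$, the prime number theorem gives
$$\sum_{y_0<n\le x}\Lambda(n)n^{ij\tau-1/U}\ll\frac{x^{1-1/U}}{|j|\tau}+|j|\tau xe^{-c_3\sqrt{\log x}}.$$
Since $\sum_{j\ne0}|h_j/j|\ll k$, condition (4) holds for large $U$, with $K_0$ depending only on $k$ and $A$.

Put $z=i\tau+v/U$, with $v$ in a compact subset of $\Re v>0$. By the classical estimates, $\log F(z)-h_1\log\zeta(1+(1+v)/U)$ is $O(\log\log U)$, and its $z$-derivative is $O((\log U)^3)$. Hence
$$|F(i\tau+1/U)|=U^{h_1+o(1)},\qquad\frac{F(z)}{F(i\tau+1/U)}\to\Big(\frac{1+v}2\Big)^{-h_1}.$$
At $v=1$, the left side of (24) therefore has modulus $U^{h_1-A+N+o(1)}$. So $\theta\ge h_1$, and hence $\theta\ge\mu$.

**If $\alpha\ne0$, then $\theta\ge\max(0,\Re\alpha)$.** Put $\eta=U^{-A}$ and
$$\Lambda_f(n)=\alpha\Lambda(n)\big(1-2\eta(1-\cos\log n)n^{-1/U}\big).$$
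Again $f\in\mathcal F(k)$, and (4) holds uniformly. With $s'=1+z+1/U$,
$$F(z)=\zeta(1+z)^\alpha\big(\zeta(s'+i)\zeta(s'-i)\zeta(s')^{-2}\big)^{\alpha\eta}.$$

First put $z=i+v/U$. Then $F/(1+z)$ is $(1+v)^{-\alpha\eta}$ times a function that is analytic and of modulus $\asymp1$ on a fixed disc about $z=i$. At $v=1$, the left side of (24) has modulus $\asymp\eta U^N$. Hence $\theta\ge0$.

Next put $z=v/U$. Then $z^\alpha F/(1+z)=H_U(z)(1+v)^{2\alpha\eta}$, where $H_U$ is analytic and bounded on a fixed disc about $0$, and $H_U(0)\to1$. Since $U^{-J-1}\le\eta$, we have, locally uniformly in $v$,
$$\frac{z^\alpha F(z)}{1+z}-\sum_{j\le J}a_jz^j=\eta\big(2\alpha\log(1+v)+p_U(v)+o(1)\big).$$
Here $p_U$ is a polynomial of degree at most $J+1$ with bounded coefficients. Pass to a subsequence on which $p_U\to p$. If $\theta<\Re\alpha$, then (24) forces $v^{-\alpha}(2\alpha\log(1+v)+p(v))$ to be a polynomial. This is impossible, because its continuation is unbounded near $v=-1$.

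When $\alpha=0$ we have $\Theta=\mu=k>0$. So the two families together give $\theta\ge\Theta$ in every case. $\square$
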